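\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\dd}{\mathbf d}
\newcommand{\pp}{\mathbf p}
\newcommand{\rr}{\mathbf r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{{\restriction}}

\title{Mad Families and Summable Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a model of set theory in which every mad family can be
relabeled so that each of its members has a convergent sum of
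reciprocals. In this model every mad family extends to an $F_\sigma$
ideal and is destroyed by a random real. So neither Laflamme families
nor random-indestructible mad families can be shown to exist in ZFC.
We also show that, in the same model, every infinite compact space
contains either $\beta\omega$ or a one-to-one statistically convergent
sequence, and every Banach space with Corson's property (C) has
Efremov's property (E). The last result shows that a question of
Plichko and Yost is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{mad family} is an infinite family $\cA$ of infinite subsets of
$\omega$ that is maximal with respect to having pairwise finite
intersections. Let us say that $X$ \emph{hits} $Y$ if $X\cap Y$ is
infinite. Then maximality means that every infinite set is hit by a
member of $\cA$. Zorn's lemma provides mad families, but it says little
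about how robust their maximality is. We recall two measures of
robustness; more can be found in \cite{BGHR,BY,Hsurvey}. As usual,
$\cc$, $\bb$, $\dd$, $\pp$, and $\rr$ denote the cardinality of the
continuum and the bounding, dominating, pseudo-intersection, and
reaping numbers.

A mad family is \emph{indestructible} by a notion of forcing if it is
still maximal in the resulting extensions. Under the continuum
hypothesis there are mad families indestructible by random forcing; see
\cite{BY}. Pelayo G\'omez \cite{PG} has recently shown, in the course
of solving Roitman's problem, that $\dd=\aleph_1$ yields a mad family
indestructible by all ${}^\omega\omega$-bounding forcings at once.

A mad family is a \emph{Laflamme family} if it is not included in any
proper $F_\sigma$ ideal on $\omega$. (Our ideals contain all finite
sets.) Laflamme \cite{L} constructed such a family under the continuum
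hypothesis, and $\pp=\cc$ is enough \cite{MS}.

For both kinds of family it has been an open problem whether the extra
hypotheses can be dropped; see \cite{BGHR,BY,Hsurvey} for these
existence problems. Closely related is the question of Brendle,
Guzm\'an, Hru\v s\'ak, and Raghavan \cite[Problem 1.3]{BGHR} whether
every mad family can be destroyed by a proper
${}^\omega\omega$-bounding forcing. By \cite{PG}, the answer is
negative when $\dd=\aleph_1$. The closest non-existence result known to
me is Raghavan's \cite{R}: consistently there are no Shelah--Stepr\=ans
mad families. These form a special class of random-indestructible
Laflamme families \cite{BGHR}.

Our main goal is to settle these problems by proving the consistency,
relative to ZFC, of the following statement. For every mad family $\cA$
there is a permutation $\pi$ of $\omega$ such that
\[
 \sum_{\pi(k)\in A}\frac1{k+1}<\infty\qquad\text{for all }A\in\cA .
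\]
When this holds, there are no Laflamme families, and one random real
destroys all mad families. In particular, the question from \cite{BGHR}
is independent of ZFC.

The plan resembles an argument of Blass \cite{B}. He views a mad family $\cA$ as a
covering of $[\omega]^\omega$ by the $G_\delta$ sets
$M(A)=\{Y\mid A\text{ hits }Y\}$. This covering has no proper
subcovering, since $A$ is covered only by $M(A)$
\cite[Lemma 10]{B}. He then eliminates mad families of unwanted sizes
by showing that, in his model, a smaller subfamily would already cover.
The subfamily is found by attaching a countable set to each relevant
name and closing off \cite[Theorem 9]{B}. We consider coverings of a part
of $[\omega]^\omega$, namely the sets on which the series above
diverges. If a subfamily of $\cA$ consists of sets where the series
converges, and if it covers that part, then the series must converge on
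all the other members of $\cA$ too.

Where Blass uses automorphisms to show that the subfamily covers, we
use a preservation argument of the kind developed by Brendle and
Hru\v s\'ak \cite{BH} and applied in \cite{HR,R}. Those papers force
with Laver trees branching into a filter, and the preservation depends
on special properties of the filter. The new ingredient here is to let
the generic sequence leave the tree, at a price, subject to a budget.
With this change the preservation argument works for every ultrafilter.

Because the ultrafilter is arbitrary, the model satisfies a dichotomy
that has uses beyond mad families. For example, it gives positive
answers to the problems of Efimov and of Moore and Mr\'owka when
convergence is replaced by statistical convergence. It also gives a
positive answer to the question of Plichko and Yost \cite{PY} whether
Corson's property (C) implies Efremov's property (E), a question whose
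answer under the continuum hypothesis is negative \cite{AMR}.

We state the dichotomy in Section 2 and apply it to mad families in
Section 3. Its consistency is proved in Section 4. Sections 5 and 6,
which involve no forcing, treat compact spaces and Banach spaces.
Section 7 lists some questions.

\section{Definitions and Elementary Facts}

A \emph{weight} is a function $w$ from $\omega$ to the positive
rationals such that $w(k)\to0$ and $\sum_kw(k)=\infty$. We write
$w(X)=\sum_{k\in X}w(k)$, and we call $X$ \emph{$w$-small} if
$w(X)<\infty$ and \emph{$w$-large} otherwise. The $w$-small sets form a
proper ideal, called a \emph{summable ideal}. It is $F_\sigma$, because
each of the sets $\{X\mid w(X)\le n\}$ is closed. Allowing real values
for $w$ would produce no new ideals. The \emph{harmonic} weight is
$w(k)=1/(k+1)$.

\begin{proposition}\label{basic}
Let $w$ be a weight.

{\rm(a)} Every one-to-one $g:\omega\to\omega$ agrees with some
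permutation of $\omega$ outside a $w$-small set.

{\rm(b)} If $w$ is harmonic, then all $w$-small sets have asymptotic
density zero.

{\rm(c)} Random forcing adds an infinite subset of $\omega$ that hits no
$w$-small set of the ground model.
\end{proposition}

\begin{proof}
(a) As $w(k)\to0$, there is an infinite $w$-small set $N$. Redefine $g$
on $N$ so that it maps $N$ bijectively onto the complement of
$g[\omega-N]$.

(b) For all $m$ and all $n>0$ we have $|X\cap n|/n\le m/n+w(X-m)$. Let
first $n$ and then $m$ tend to infinity.

(c) Consider the product measure on $\mathcal P(\omega)$ that puts $k$
into a set with probability $p_k=\min\{w(k),1/2\}$. Every point has
measure at most $\prod_k(1-p_k)=0$. So the measure algebra is the random
algebra, and almost every set is infinite. If $A$ is $w$-small then, by
the Borel--Cantelli lemma, the sets that hit $A$ form a null Borel set.
The generic set avoids all null Borel sets coded in the ground model.
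\end{proof}

All ultrafilters below are non-principal ultrafilters on $\omega$. A
\emph{pseudo-intersection} of a family $\cC$ is an infinite set $B$ such
that $B-C$ is finite for every $C\in\cC$. Every countable subfamily of
an ultrafilter has one.

\begin{definition}
The \emph{summable dichotomy}, abbreviated (D), is the following
statement. For every weight $w$, every ultrafilter $\cW$, and every
family $\cY$ of pairs $(Y_0,Y_1)$ of subsets of $\omega$, at least one
of these alternatives holds.
\begin{itemize}
\item[(D1)] There is a strictly increasing $g:\omega\to\omega$ such
that, for each $(Y_0,Y_1)\in\cY$, at least one of $g^{-1}[Y_0]$ and
$g^{-1}[Y_1]$ is $w$-small.
\item[(D2)] There is a countable $\cC\subseteq\cW$ such that, whenever
$\cB$ is a family of fewer than $\cc$ pseudo-intersections of $\cC$,
there is a pair in $\cY$ both of whose components hit every member of
$\cB$.
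\end{itemize}
\end{definition}

We shall often apply (D) to a family of sets rather than pairs. It is
then understood that each set $Y$ is identified with the pair $(Y,Y)$.

As an example, let $\cY$ consist of all the pairs $(Y,\omega-Y)$. Then
(D1) fails, since $\omega$ can be cut into two $w$-large pieces. If
$\cC$ is as in (D2) and $B$ is a pseudo-intersection of $\cC$, then any
fewer than $\cc$ infinite subsets of $B$ are split by a single set. Thus
(D) implies $\rr=\cc$.

\section{Consequences for Mad Families}

\begin{theorem}\label{mad}
Assume {\rm(D)}. For every mad family $\cA$ and every weight $w$, there
is a permutation $\pi$ of $\omega$ such that $\pi^{-1}[A]$ is $w$-small
for all $A\in\cA$.
\end{theorem}

\begin{proof}
Since $\cA$ is infinite, no finite union of its members is cofinite. So
there is an ultrafilter $\cW$ disjoint from $\cA$. We check that (D2)
fails for $\cW$ and the family $\cA$.

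Let $\cC\subseteq\cW$ be countable. Any pseudo-intersection of $\cC$ is
hit by some $A_0\in\cA$, so $\cC$ has a pseudo-intersection
$B_0\subseteq A_0$. As $\omega-A_0\in\cW$, it also has a
pseudo-intersection $B_1$ disjoint from $A_0$. The only member of $\cA$
that hits $B_0$ is $A_0$. Hence no member of $\cA$ hits both $B_0$ and
$B_1$.

Therefore (D1) holds. Proposition \ref{basic}(a) converts its $g$ into
the required permutation.
\end{proof}

\begin{corollary}\label{madcor}
Assume {\rm(D)}. Then every mad family is included in a summable ideal,
is carried into the density zero ideal by a permutation of $\omega$, and
is destroyed by random forcing. In particular, there are no Laflamme
families.
\end{corollary}

\begin{proof}
Let $w$ be harmonic and let $\pi$ be as in Theorem \ref{mad}. Then
$w\circ\pi^{-1}$ is a weight for which all members of the family are
small. The other assertions follow from parts (b) and (c) of
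Proposition \ref{basic}.
\end{proof}

By the results quoted in the introduction, it follows that (D) is false
if $\dd=\aleph_1$ or $\pp=\cc$.

\section{Consistency of the Dichotomy}

\begin{theorem}\label{main}
Let $\kappa$ be an uncountable regular cardinal such that
$\mu^{\aleph_0}<\kappa$ for all $\mu<\kappa$. Let $S$ be the set of
ordinals below $\kappa$ of uncountable cofinality, and assume
$\diamondsuit(S)$. Then there is a finite support iteration of
$\sigma$-centered forcings that forces $\cc=\kappa$ and {\rm(D)}.
\end{theorem}

In $L$, the hypotheses hold for $\kappa=\aleph_2$, and more generally
for the successor of any cardinal of uncountable cofinality. So (D) is
consistent if ZFC is, and it puts no bound on $\cc$.

\begin{proof}[Proof of Theorem \ref{main}]
There are three parts. We first describe a forcing that adds one
function $g$ and show that it creates a covering of the large sets. We
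next show that such coverings survive all further forcing of the same
sort. Finally we iterate, and a closing-off argument gives (D).

Fix a weight $w$ and an ultrafilter $\cW$. ``For most $m$'' will mean
``for all $m$ in some member of $\cW$.'' The letters $\sigma,\tau,\rho$
denote finite, strictly increasing sequences of natural numbers. We
write $\tau m$ for $\tau$ followed by $m$; this notation presupposes
that $m$ exceeds all terms of $\tau$.

A \emph{guide} is a function $T$ assigning to each $\tau$ a set
$T(\tau)\in\cW$. For guides, $U\subseteq T$ means that
$U(\tau)\subseteq T(\tau)$ for all $\tau$. If $\sigma\subseteq\tau$, the
\emph{cost} of going from $\sigma$ to $\tau$ is
\[
 c_T(\sigma,\tau)=
 w\bigl(\{k\mid |\sigma|\le k<|\tau|\text{ and }
                \tau(k)\notin T(\tau\res k)\}\bigr).
\]
A condition in $Q=Q(\cW,w)$ is a triple $(\sigma,\eps,T)$, where $\eps$
is a positive rational and $T$ is a guide. We call $\sigma$ its
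\emph{stem} and $(\sigma,\eps)$ its \emph{state}. Extension is defined
by putting $(\tau,\eta,U)\le(\sigma,\eps,T)$ if
\[
 \tau\supseteq\sigma,\qquad
 U(\rho)\subseteq T(\rho)\text{ for all }\rho\supseteq\tau,\qquad
 c_T(\sigma,\tau)+\eta\le\eps .
\]
(So a condition promises that the places where the generic sequence
disobeys $T$, from now on, have total weight at most $\eps$.) This
relation is transitive, because costs add along a sequence and shrinking
a guide can only raise them. Finitely many conditions with the same
state have a common extension, obtained by intersecting their guides.
So $Q$ is $\sigma$-centered. Stems can be lengthened at no cost by
obeying the guide. Thus the union of the stems in a generic filter $G$
is a strictly increasing function $g:\omega\to\omega$.

We set up some notation for the next two lemmas. Call a condition
$p=(\sigma,2\eps,T)$ \emph{roomy} if $w(k)\le\eps$ for all
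$k\ge|\sigma|$. Since $w(k)\to0$, every condition has roomy extensions
with arbitrarily long stems. Given such a $p$ and $\tau\supseteq\sigma$,
let $R(\tau)$ be the set of positive numbers of the form
$\eps-c_U(\sigma,\tau)$, where $U\subseteq T$ is a guide. This set is
finite, as each cost is the weight of a subset of $|\tau|$. Since
$c_T(\sigma,\tau)\le c_U(\sigma,\tau)$ and $w(|\tau|)\le\eps$, we have
\begin{equation}\label{room}
 (\tau m,\eta,T)\le(\tau,\eta+w(|\tau|),T)\le p
 \qquad\text{for all }\eta\in R(\tau)\text{ and all }m.
\end{equation}
Suppose next that $U\subseteq T$ and that $G$ contains the extension
$(\sigma,\eps,U)$ of $p$. For $k\ge|\sigma|$, let
$\eta_k=\eps-c_U(\sigma,g\res k)$. Then
\begin{equation}\label{run}
 \eta_k\in R(g\res k)\qquad\text{and}\qquad(g\res k,\eta_k,U)\in G.
\end{equation}
Indeed, $G$ contains an extension of $(\sigma,\eps,U)$ whose stem has
length at least $k$. That extension shows that $\eta_k>0$, and it also
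extends $(g\res k,\eta_k,U)$.

If $\dot Y$ is a name for a subset of $\omega$ and $(\tau,\eta)$ is a
state, let
\[
 Y(\tau,\eta)=\{n\mid\text{no condition with state }(\tau,\eta)
                     \text{ forces }n\notin\dot Y\}.
\]
The definition of extension immediately gives
\begin{gather}
 Y(\tau,\zeta)\subseteq Y(\tau,\eta)\quad\text{if }\zeta\le\eta,
 \label{mono}\\
 Y(\tau m,\eta)\subseteq Y(\tau,\eta+w(|\tau|))\quad\text{for all }m,
 \label{paid}\\
 n\notin Y(\tau,\eta)\implies
 n\notin Y(\tau m,\eta)\text{ for most }m.
 \label{free}
\end{gather}
For \eqref{free}, note that $(\tau m,\eta,T)\le(\tau,\eta,T)$ whenever
$m\in T(\tau)$.

\begin{lemma}\label{cover}
Suppose $Q$ forces that $\dot Y$ is $w$-large. Then there is a countable
$\cC\subseteq\cW$ such that, for every pseudo-intersection $B$ of $\cC$
in the ground model, $Q$ forces that $\dot g^{-1}[B]$ hits $\dot Y$.
\end{lemma}

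\begin{proof}
For each state $(\tau,\eta)$, let
\[
 E(\tau,\eta)=\{m\mid |\tau|\in Y(\tau m,\eta)\}.
\]
Let $\cC$ consist of those sets $E(\tau,\eta)$ that are in $\cW$, and
let $B$ be a pseudo-intersection of $\cC$. It is enough to show that
every roomy $p=(\sigma,2\eps,T)$ has an extension forcing some
$k\ge|\sigma|$ into $\dot Y\cap\dot g^{-1}[B]$.

We claim that $E(\tau,\eta)\in\cW$ for some $\tau\supseteq\sigma$ and
some $\eta\in R(\tau)$. Suppose not. Whenever $\tau\supseteq\sigma$,
$\eta\in R(\tau)$, and $m\notin E(\tau,\eta)$, choose a guide
$T_{\tau m,\eta}$ such that
\[
 (\tau m,\eta,T_{\tau m,\eta})\Vdash|\tau|\notin\dot Y.
\]
For $\rho\supseteq\sigma$, let
\[
 U(\rho)=\Bigl(T(\rho)-\bigcup_{\eta\in R(\rho)}E(\rho,\eta)\Bigr)
         \cap\bigcap T_{\tau m,\eta}(\rho),
\]
where the last intersection is over the finitely many chosen guides with
$\tau m\subseteq\rho$. For other $\rho$, let $U(\rho)=T(\rho)$. As $\cW$
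is an ultrafilter, our supposition makes $U$ a guide.

Let $G$ be generic and contain $(\sigma,\eps,U)$. Consider any
$k\ge|\sigma|$ with $g(k)\in U(g\res k)$. Then $\eta_{k+1}=\eta_k$ and
$g(k)\notin E(g\res k,\eta_k)$. By \eqref{run}, $G$ contains
$(g\res(k+1),\eta_k,U)$. This extends the condition with the same state
and with guide $T_{g\res(k+1),\eta_k}$, so $k\notin Y$. Thus $g$
disobeys $U$ at every $k\in Y$ with $k\ge|\sigma|$. These $k$ have total
weight at most $\eps$, although $Y$ is $w$-large. This proves the claim.

Fix $\tau$ and $\eta$ as in the claim, and choose
$m\in B\cap E(\tau,\eta)$. By \eqref{room}, $(\tau m,\eta,T)$ extends
$p$. It forces $\dot g(|\tau|)=m\in B$. Since
$|\tau|\in Y(\tau m,\eta)$, it has an extension forcing
$|\tau|\in\dot Y$.
\end{proof}

We turn to preservation. Let $v$ be a weight, possibly different from
$w$. Call a notion of forcing \emph{$v$-good} if, for every name
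$\dot Y$ that is forced to be $v$-large, there is a countable family
$\cZ$ of $v$-large sets with the following property: every ground model
set that hits all members of $\cZ$ is forced to hit $\dot Y$.

With ``infinite'' in place of ``$v$-large,'' this is the strong
preservation of $\omega$-hitting families of \cite{BH}; such families
go back to Dow \cite{D}. The analysis of names by what a stem fails to
exclude goes back to Baumgartner and Dordal \cite{BD}.

\begin{lemma}\label{good}
$Q(\cW,w)$ is $v$-good for every weight $v$.
\end{lemma}

\begin{proof}
Let $\dot Y$ be forced to be $v$-large, and let $\cZ$ consist of those
sets $Y(\tau,\eta)$ that are $v$-large. We claim that the conditions
whose states $(\tau,\eta)$ satisfy $Y(\tau,\eta)\in\cZ$ are dense. This
will suffice. For if $B$ hits all members of $\cZ$, then any such
condition can be extended to force an arbitrarily large element of
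$B\cap Y(\tau,\eta)$ into $\dot Y$.

Suppose the claim fails. Then there is a roomy $p=(\sigma,2\eps,T)$ such
that $Y(\tau,\eta)$ is $v$-small whenever $(\tau,\eta)$ is the state of
an extension of $p$.

Consider any $\tau\supseteq\sigma$ and $\eta\in R(\tau)$. By
\eqref{room}, the set $Z=Y(\tau,\eta+w(|\tau|))$ is $v$-small. By
\eqref{paid}, it includes $Y(\tau m,\eta)$ for every $m$. Choose a
finite $F\subseteq Z$ with $v(Z-F)<2^{-|\tau|}$. By \eqref{free}, most
$m$ satisfy $Y(\tau m,\eta)\cap F\subseteq Y(\tau,\eta)$, and hence
\begin{equation}\label{step}
 v\bigl(Y(\tau m,\eta)-Y(\tau,\eta)\bigr)<2^{-|\tau|}.
\end{equation}
As each $R(\tau)$ is finite, there is a guide $U\subseteq T$ such that
\eqref{step} holds for all $\tau\supseteq\sigma$, all $\eta\in R(\tau)$,
and all $m\in U(\tau)$.

Let $G$ be generic and contain $(\sigma,\eps,U)$, and put
$Y_k=Y(g\res k,\eta_k)$ for $k\ge|\sigma|$. The first of these sets is
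$v$-small. If $g(k)\in U(g\res k)$, then $\eta_{k+1}=\eta_k$, so
$v(Y_{k+1}-Y_k)<2^{-k}$ by \eqref{run} and \eqref{step}. If
$g(k)\notin U(g\res k)$, then $\eta_{k+1}=\eta_k-w(k)$, so
$Y_{k+1}\subseteq Y_k$ by \eqref{paid}. It follows that $\bigcup_kY_k$
is $v$-small.

But this union includes $Y$. To see this, let $n\in Y$, and take an
extension of $(\sigma,\eps,U)$ in $G$ that forces $n\in\dot Y$. Its
state has the form $(g\res k,\zeta)$ with $\zeta\le\eta_k$. Conditions
with the same state are compatible, so $n\in Y(g\res k,\zeta)$, and
\eqref{mono} gives $n\in Y_k$. Thus $Y$ is $v$-small, a contradiction.
\end{proof}

The next lemma adapts the iteration theorem of \cite{BH} to our setting.

\begin{lemma}\label{iter}
Let $v$ be a weight. A finite support iteration of ccc forcings, each of
which is forced to be $v$-good, is $v$-good.
\end{lemma}

\begin{proof}
We use induction on the length $\gamma$ of the iteration $P_\gamma$, the
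case $\gamma=0$ being trivial. Let $\dot Y$ be forced to be $v$-large.

If $\gamma=\beta+1$, the goodness of the last factor provides
$P_\beta$-names $\dot Z_n$, for $n\in\omega$, enumerating a suitable
family in the $P_\beta$-extension. Apply the induction hypothesis to
each $\dot Z_n$ and take the union of the resulting families.

If $\gamma$ has uncountable cofinality then, by the countable chain
condition, $\dot Y$ is equivalent to a $P_\beta$-name for some
$\beta<\gamma$, and the induction hypothesis applies.

Finally, let $\gamma$ be the limit of an increasing sequence
$(\gamma_j)_{j\in\omega}$. Let $\dot Z_j$ be the $P_{\gamma_j}$-name for
\[
 \{n\mid(\exists r\in P_\gamma)\
   r\res\gamma_j\in\dot G_{\gamma_j}\text{ and }r\Vdash n\in\dot Y\}.
\]
This set includes $Y$ in the full extension, so it is forced to be
$v$-large. Let $\cZ$ be the union of the families that the induction
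hypothesis gives for the $\dot Z_j$. Suppose $B$ hits all members of
$\cZ$, and let $p\in P_\gamma$ and $l\in\omega$ be given. Choose $j$
with $p\in P_{\gamma_j}$. As $B$ is forced to hit $\dot Z_j$, there are
$n\in B-l$, a condition $r\in P_\gamma$ forcing $n\in\dot Y$, and a
common extension $p'\in P_{\gamma_j}$ of $p$ and $r\res\gamma_j$. Then
$p'$ followed by $r\res[\gamma_j,\gamma)$ extends $p$ and forces
$n\in\dot Y$. So $B$ is forced to hit $\dot Y$.
\end{proof}

We can now define the forcing for the theorem. It is a finite support
iteration $P_\kappa$ whose factor at stage $\delta$ is
$Q(\dot\cW_\delta,\dot w_\delta)$, for names to be specified in a
moment. We write $V_\delta$ for the extension by $P_\delta$. Conditions
in the factors are coded by reals, and we use only nice names for reals.
The hypothesis on $\kappa$ then gives, by induction, that
$P_\delta\in H(\kappa)$ and that there are fewer than $\kappa$ nice
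$P_\delta$-names for reals, for each $\delta<\kappa$. If
$\delta\le\kappa$ has uncountable cofinality, then each such name is a
$P_\xi$-name for some $\xi<\delta$. Since reals are added cofinally
often, $\cc=\kappa$ in $V_\kappa$.

The names $\dot\cW_\delta$ and $\dot w_\delta$ are chosen by the usual
guessing procedure. Fix a $\diamondsuit(S)$-sequence $(D_\delta)$. Its
existence implies $\kappa^{<\kappa}=\kappa$, so we can also fix a
bijection $e:\kappa\to H(\kappa)$. Suppose $\delta\in S$ and
\[
 e[D_\delta]=\{(0,\dot w)\}\cup(\{1\}\times N),
\]
where $\dot w$ is a $P_\delta$-name for a weight and $N$ is a set of
$P_\delta$-names whose values are forced to constitute an ultrafilter of
$V_\delta$. Then we use this weight and this ultrafilter at stage
$\delta$. At all other stages the choice is arbitrary.

Let us verify that, for any ultrafilter $\cW$ and weight $w$ in
$V_\kappa$, the set
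\begin{equation}\label{guess}
 \{\delta\in S\mid \cW_\delta=\cW\cap V_\delta\text{ and }w_\delta=w\}
\end{equation}
is stationary. Choose names $\dot\cW$ and $\dot w$ that are forced to be
an ultrafilter and a weight, with $\dot w$ nice. Let $N$ be the set of
nice $P_\kappa$-names forced to be in $\dot\cW$, and let
$K=\{(0,\dot w)\}\cup(\{1\}\times N)$. For each nice name $\dot A$ for a
subset of $\omega$, choose $\dot A'\in N$ that is forced to be either
$\dot A$ or its complement. There is a club of $\delta$ such that
\begin{itemize}
\item $\dot w$ is a $P_\delta$-name and $(0,\dot w)\in e[\delta]$;
\item for $\dot A\in N$, we have $(1,\dot A)\in e[\delta]$ if and only
if $\dot A$ is a $P_\xi$-name for some $\xi<\delta$;
\item if $\dot A$ is a $P_\xi$-name for some $\xi<\delta$, then the same
is true of $\dot A'$.
\end{itemize}
For $\delta\in S$ in this club, the values of the names $\dot A$ with
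$(1,\dot A)\in K\cap e[\delta]$ lie in $\cW\cap V_\delta$, and they
include one set from each complementary pair in $V_\delta$. So they
constitute $\cW\cap V_\delta$. Stationarily many such $\delta$ satisfy
$e[D_\delta]=K\cap e[\delta]$, and ccc forcing preserves stationary
sets. This shows that \eqref{guess} is stationary.

It remains to prove (D). Work in $V_\kappa$, let $w$, $\cW$, and $\cY$
be given, and suppose (D2) fails. For each countable $\cC\subseteq\cW$,
choose a family $\cB(\cC)$ of fewer than $\kappa$ pseudo-intersections
of $\cC$ such that no pair in $\cY$ has both components hitting all
members of $\cB(\cC)$. For $\xi<\kappa$, fewer than $\kappa$ of these
$\cC$ lie in $V_\xi$. So there is a club of $\delta$ such that
$\cB(\cC)\subseteq V_\delta$ whenever $\cC\in V_\xi$ and $\xi<\delta$.
Choose $\delta$ in this club and in the set \eqref{guess}. As $\delta$
has uncountable cofinality,
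\begin{equation}\label{closed}
 \cB(\cC)\subseteq V_\delta\qquad
 \text{for every countable }\cC\subseteq\cW_\delta\text{ in }V_\delta.
\end{equation}
We show that the function $g$ added at stage $\delta$ is as required in
(D1).

Suppose, on the contrary, that $(Y_0,Y_1)\in\cY$ and that both
$g^{-1}[Y_0]$ and $g^{-1}[Y_1]$ are $w$-large. The model $V_\kappa$ is
obtained from $V_{\delta+1}$ by the rest of the iteration, which is
$w$-good by Lemmas \ref{good} and \ref{iter}. So $V_{\delta+1}$ contains
a sequence $(Z_n)_{n\in\omega}$ of $w$-large sets such that every set in
$V_{\delta+1}$ that hits all the $Z_n$ also hits both sets
$g^{-1}[Y_i]$. In $V_\delta$, take a sequence of
$Q(\cW_\delta,w)$-names for the $Z_n$, each forced to be $w$-large.
Apply Lemma \ref{cover} to each name, and let $\cC$ be the union of the
resulting families. Thus $\cC$ is a countable subset of $\cW_\delta$ in
$V_\delta$.

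Now let $B\in\cB(\cC)$. By \eqref{closed}, $B$ is a pseudo-intersection
of $\cC$ lying in $V_\delta$. So $g^{-1}[B]$ hits all the $Z_n$. It
belongs to $V_{\delta+1}$, so it hits both sets $g^{-1}[Y_i]$. As $g$ is
one-to-one, $B$ hits both $Y_0$ and $Y_1$. Since $B$ was an arbitrary
member of $\cB(\cC)$, this contradicts the choice of $\cB(\cC)$.
\end{proof}

\begin{remark}
The model satisfies $\bb=\cc$, because $Q(\cW,w)$ adds a dominating
real. Indeed, let $f$ be a non-decreasing function in the ground model.
Densely many conditions have $\min T(\tau)\ge f(|\tau|)$ for all $\tau$,
so $\{j\mid g(j)<f(j)\}$ is $w$-small. Let $k'$ be the least number with
$w([k,k'])\ge1$. For all large $k$, some $j\in[k,k']$ has
$g(j)\ge f(j)$, and then $g(k')\ge f(k)$.

So $\bb=\cc$ cannot replace $\pp=\cc$ in the construction of Laflamme
families. Also, $\bb=\cc$ yields Cohen-indestructible mad families
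\cite{Hrat}, so the analog of that theorem for random forcing is not
provable.
\end{remark}

\section{Compact Spaces}

All spaces in this section are Hausdorff. A sequence $(x_k)$
\emph{$w$-converges} to $x$ if $\{k\mid x_k\notin O\}$ is $w$-small for
every neighborhood $O$ of $x$. It \emph{converges statistically} if all
these sets have density zero. By Proposition \ref{basic}(b),
$w$-convergence for the harmonic weight implies statistical convergence.

Efimov's problem asks whether every infinite compact space contains
either a copy of $\beta\omega$ or a one-to-one convergent sequence. In
our model the answer is negative, since Dow and Shelah \cite{DS}
constructed a counterexample from $\bb=\cc$. For $w$-convergence,
however, the answer is positive.

\begin{theorem}\label{efimov}
Assume {\rm(D)}, and let $w$ be a weight. A compact space $K$ contains
no copy of $\beta\omega$ if and only if every sequence in $K$ has a
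$w$-convergent subsequence. In particular, every infinite compact space
contains a copy of $\beta\omega$ or a one-to-one statistically
convergent sequence.
\end{theorem}

\begin{proof}
Disjoint subsets of $\omega$ have disjoint closures in $\beta\omega$,
and $\omega$ is the union of two disjoint $w$-large sets. So the
sequence $0,1,2,\dots$ in $\beta\omega$ has no $w$-convergent
subsequence. This proves the ``if'' part.

For the converse, let $(x_n)$ be a sequence in $K$. For $F\subseteq K$,
write $\hat F=\{n\mid x_n\in F\}$. Apply (D), with any ultrafilter, to
the family of pairs $(\hat F_0,\hat F_1)$ where $F_0$ and $F_1$ are
disjoint closed sets.

Suppose $g$ is as in (D1). There is a point $x$ such that
$g^{-1}[\hat O]$ is $w$-large for all neighborhoods $O$ of $x$, for
otherwise compactness would make $\omega$ a finite union of $w$-small
sets. Given an open $O\ni x$, choose a closed neighborhood
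$F_0\subseteq O$ of $x$, and let $F_1=K-O$. Since $g^{-1}[\hat F_0]$ is
$w$-large, $g^{-1}[\hat F_1]$ is $w$-small. So $(x_{g(k)})$
$w$-converges to $x$.

Suppose instead that $\cC$ is as in (D2), and fix a pseudo-intersection
$B$ of $\cC$. We choose pairs of disjoint closed sets
$(F^\alpha_0,F^\alpha_1)$, by recursion on $\alpha<\cc$, so that
\[
 B\cap\bigcap_{\alpha\in\operatorname{dom}(s)}\hat F^\alpha_{s(\alpha)}
\]
is infinite for every finite partial function $s$ from $\cc$ to $2$. At
each step, fewer than $\cc$ sets of this form have been defined, and
they are all pseudo-intersections of $\cC$. So (D2) provides the next
pair.

Let $L=\bigcap_\alpha(F^\alpha_0\cup F^\alpha_1)$. Define
$\varphi:L\to{}^{\cc}2$ by $\varphi(y)(\alpha)=i$ if $y\in F^\alpha_i$.
This map is continuous, and it is onto by compactness. Regard
$\beta\omega$ as a subspace of ${}^{\cc}2$, and choose $y_n\in L$ with
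$\varphi(y_n)=n$. The map $n\mapsto y_n$ extends to a continuous
$\psi:\beta\omega\to L$, and $\varphi\circ\psi$ is the identity. So
$\psi$ embeds $\beta\omega$ in $K$.
\end{proof}

Some hypothesis is needed here. Under the continuum hypothesis,
Talagrand \cite{T} constructed an infinite compact $K$ such that $C(K)$
is a Grothendieck space with no quotient isomorphic to $\ell_\infty$.
This $K$ contains no copy of $\beta\omega$. Nor does it contain a
one-to-one statistically convergent sequence, for the averages of the
corresponding point masses would converge weak* but not weakly. Haydon,
Levy, and Odell \cite{HLO} showed that there are no such Grothendieck
spaces if $\pp=\cc>\aleph_1$.

Theorem \ref{efimov} gives a counterpart of their result for the
\emph{Nikodym property}. A Boolean algebra has this property if every
pointwise bounded sequence of bounded, finitely additive, signed
measures on it is bounded in total variation.

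\begin{corollary}
Assume {\rm(D)}. Every infinite Boolean algebra with the Nikodym
property has $\mathcal P(\omega)$ as a homomorphic image.
\end{corollary}

\begin{proof}
Otherwise its Stone space contains no copy of $\beta\omega$. Fix a
weight $w$ and a one-to-one sequence $(x_k)$ that $w$-converges to a
point $x$. With $\delta_y$ denoting the point mass at $y$, let
\[
 \nu_n=\sum_{k<n}w(k)(\delta_{x_k}-\delta_x).
\]
If $O$ is clopen and $x\notin O$, then
$|\nu_n(O)|\le w(\{k\mid x_k\in O\})<\infty$. The same bound holds for
the complement of $O$, as $\nu_n$ has total mass zero. But the total
variation of $\nu_n$ tends to infinity.
\end{proof}

Theorem \ref{efimov} gives no control over the limit. The next lemma
deals with a prescribed limit. Its second alternative is obtained by the
classical free sequence construction of Arhangel'ski\u\i\ and
\v Sapirovski\u\i.

\begin{lemma}\label{freeseq}
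Assume {\rm(D)}, and let $w$ be a weight. Let $x$ be a cluster point of
a sequence $(x_n)$ in a compact space $K$, and let $\Phi$ be a linear
space of continuous real functions on $K$. Then at least one of the
following holds.

{\rm(a)} There is a subsequence $(x_{g(k)})$ such that $f(x_{g(k)})$
$w$-converges to $f(x)$ for every $f\in\Phi$.

{\rm(b)} There are $f_\alpha\in\Phi$ and $z_\alpha\in K$, for
$\alpha<\omega_1$, and a point $z$ in the closure of
$\{z_\gamma\mid\gamma<\omega_1\}$, such that
$f_\alpha(z_\gamma)\ge f_\alpha(z)+1$ whenever $\gamma\le\alpha$.
\end{lemma}

\begin{proof}
Let $\cW$ be an ultrafilter along which $(x_n)$ converges to $x$. For
$f\in\Phi$, let
\[
 Y_f=\{n\mid f(x_n)\ge f(x)+2\},\qquad
 N_f=\{n\mid f(x_n)\le f(x)+1\}.
\]
Note that $N_f\in\cW$. Apply (D) to the family of sets $Y_f$. If (D1)
holds, then so does (a), because $\Phi$ is closed under multiplication
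by real scalars.

So let $\cC$ be as in (D2). Call a set \emph{ample} if it includes a
pseudo-intersection of $\cC$. All members of $\cW$ are ample. We choose
the $f_\alpha$ recursively. At step $\alpha$, consider the countably
many ample sets that are finite intersections of sets $Y_{f_\beta}$ and
$N_{f_\beta}$ with $\beta<\alpha$, counting $\omega$ as the empty
intersection. Pick a pseudo-intersection of $\cC$ inside each of them,
and choose $f_\alpha$ so that $Y_{f_\alpha}$ hits all the sets picked.
Then each of these ample sets stays ample when intersected with
$Y_{f_\alpha}$.

It follows, by induction on $|H|$, that
\[
 \bigcap_{\beta\in F}N_{f_\beta}\cap\bigcap_{\alpha\in H}Y_{f_\alpha}
\]
is ample whenever $F$ and $H$ are finite subsets of $\omega_1$ and all
members of $F$ precede all members of $H$. So, by compactness, for each
$\gamma<\omega_1$ there is $z_\gamma\in K$ with
\[
 f_\beta(z_\gamma)\le f_\beta(x)+1\quad(\beta<\gamma),\qquad
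 f_\alpha(z_\gamma)\ge f_\alpha(x)+2\quad(\alpha\ge\gamma).
\]
Choose $z$ in the closures of all the sets
$\{z_\gamma\mid\gamma>\beta\}$ for $\beta<\omega_1$. Then
$f_\beta(z)\le f_\beta(x)+1$ for every $\beta$, and (b) follows.
\end{proof}

A space has \emph{countable tightness} if each point in the closure of a
set is in the closure of a countable subset. The Moore--Mr\'owka problem
asks whether compact spaces of countable tightness are sequential, that
is, whether their closures can be computed by repeatedly taking limits
of sequences. Balogh \cite{Bal} proved this from the proper forcing
axiom. For ordinary limits, the repetition cannot be avoided. Under (D),
a single round of statistical limits is enough.

\begin{theorem}\label{tight}
Assume {\rm(D)}, and let $w$ be a weight. If $K$ is a compact space of
countable tightness and $x$ is in the closure of $A\subseteq K$, then
some sequence in $A$ $w$-converges to $x$.
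\end{theorem}

\begin{proof}
We may assume that $A$ is countable. List it as $(x_n)$ with each point
repeated infinitely often, and apply Lemma \ref{freeseq} with $\Phi$ the
space of all continuous real functions on $K$. In case (b), $f_\alpha$
shows that $z$ is not in the closure of
$\{z_\gamma\mid\gamma\le\alpha\}$. As this holds for every
$\alpha<\omega_1$, it contradicts countable tightness. So (a) holds, and
by Urysohn's lemma the subsequence $w$-converges to $x$.
\end{proof}

\section{Banach Spaces}

Let $X$ be a real Banach space. It has \emph{Corson's property} (C) if
every family of closed convex subsets of $X$ with empty intersection has
a countable subfamily with empty intersection. It has \emph{Efremov's
property} (E) if every point in the weak* closure of a bounded convex
set $C\subseteq X^*$ is the weak* limit of a sequence in $C$.

By a theorem of Pol \cite{P}, (E) implies (C). Plichko and Yost
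\cite{PY} asked about the converse. Avil\'es, Mart\'\i nez-Cervantes,
and Rodr\'\i guez \cite{AMR} refuted it under the continuum hypothesis,
using the Johnson--Lindenstrauss space of a suitable mad family. In the
other direction, Mart\'\i nez-Cervantes and Poveda \cite{MP} showed,
under the proper forcing axiom, that (C) makes the dual ball weak*
sequential. We obtain the full converse from (D).

\begin{theorem}
Assume {\rm(D)}. Then every Banach space with property {\rm(C)} has
property {\rm(E)}.
\end{theorem}

\begin{proof}
Let $X$ have property (C). All closures in $X^*$ will be weak* closures.
We begin with the easy half of Pol's characterization of (C).
\begin{itemize}
\item[$(*)$] If $z$ is in the closure of $A\subseteq X^*$, then $z$ is
in the closed convex hull of a countable subset of $A$.
\end{itemize}
Indeed, the closed convex sets $\{f\in X\mid y(f)\ge z(f)+1\}$, for
$y\in A$, have empty intersection. So the same is true with $y$ ranging
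over some countable $A_0\subseteq A$. Then no $f\in X$ strictly
separates $z$ from the closed convex hull of $A_0$, and the
Hahn--Banach theorem gives $(*)$.

Now let $x$ be in the closure of a bounded convex set $C\subseteq X^*$.
Apply $(*)$ to $x$ and $C$, and list the rational convex combinations of
the resulting countable set as $(x_n)$, repeating each infinitely often.
This is a sequence in $C$ with $x$ as a cluster point. Apply Lemma
\ref{freeseq} with the harmonic weight, with the closure of $C$ as $K$,
and with the evaluations at elements of $X$ as $\Phi$.

In case (b), $f_\alpha$ separates $z$ from the closed convex hull of
$\{z_\gamma\mid\gamma\le\alpha\}$, for every $\alpha<\omega_1$. This
contradicts $(*)$. So (a) holds. For each $f\in X$, the bounded sequence
of reals $x_{g(k)}(f)$ converges statistically to $x(f)$, and therefore
its arithmetic means converge to $x(f)$. Thus the points
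\[
 \frac1n\sum_{k<n}x_{g(k)},
\]
which belong to $C$, converge weak* to $x$.
\end{proof}

\section{Questions}

1.\quad Our forcing adds dominating reals, and by \cite{PG} the
conclusion of Corollary \ref{madcor} requires $\dd>\aleph_1$. Is that
conclusion consistent with $\bb=\aleph_1$? Does (D) imply $\bb=\cc$?

\smallskip
2.\quad For which Borel ideals $\mathcal I$ is it consistent that every
mad family is carried into $\mathcal I$ by a permutation of $\omega$? By
Theorem \ref{mad}, any ideal that includes a summable ideal will do. The
proof of Lemma \ref{good} uses the fact that small sets have tails of
arbitrarily small weight, so it does not apply to all $F_\sigma$ ideals.

\smallskip
3.\quad Mad families provide the counterexample in \cite{AMR}. Are they
the only obstruction? Specifically, does the conclusion of Theorem
\ref{mad} imply that of Theorem \ref{tight}, or the equivalence of (C)
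and (E)?

\end{document}
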